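\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\bP}{\mathbb P}
\newcommand{\im}{\mathrm i}\newcommand{\e}{\varepsilon}\newcommand{\id}{\mathrm{id}}
\newcommand{\tw}{{\tt w}}\newcommand{\nls}{{\tt NLS}}
\newcommand{\cJ}{\mathcal J}\newcommand{\cI}{\mathcal I}\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}\newcommand{\sN}{\mathsf N}\newcommand{\sH}{\mathsf H}
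\newcommand{\sm}{\mathsf m}\newcommand{\pp}{\mathsf p}
\newcommand{\bj}{\mathbf j}\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\wh}{\widehat}

\title{Non relativistic limit of the nonlinear Klein--Gordon equation:\\
almost every NLS solution is a uniform in time limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every $H^s$ solution of the defocusing cubic NLS on the circle, of any size, is the limit as $c\to\infty$, uniformly for $t\in\R$ and in the $H^s$ norm, of Gauge transformed solutions of the cubic Klein--Gordon equation. For a set of values of $c$ of finite measure, we use a vanishing correction of the Gauge frequency and of the velocity of the frame. For finite gap solutions we obtain the optimal rate $c^{-2}$ in analytic norms. We also exhibit solutions which cannot be approximated in $H^2$, so that ``almost every'' cannot be replaced by ``every''. Earlier results of this kind concern special families of small solutions.
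\end{abstract}

\tableofcontents

\section{Main result}

We consider the real Klein--Gordon (KG) equation
\begin{equation}\label{KG}
c^{-2}u_{tt}-u_{xx}+c^2u+a_1u^3=0,\qquad a_1=\pm1,\quad x\in\T=\R/2\pi\Z,
\end{equation}
for large $c$. With $\tw:=(1-c^{-2}\partial_x^2)^{1/2}$ and $\psi:=(\tw^{1/2}u+\im c^{-2}\tw^{-1/2}u_t)/\sqrt2$ it becomes
\begin{equation}\label{KGpsi}
\im\psi_t=c^2\tw\psi+\frac{a_1}4\tw^{-1/2}\big[\tw^{-1/2}(\psi+\bar\psi)\big]^3 .
\end{equation}
The formal limit equation for $e^{\im c^2t}\psi$ is the NLS
\begin{equation}\label{NLS}
\im\varphi_t=-\frac12\varphi_{xx}+\frac34a_1|\varphi|^2\varphi .
\end{equation}
Bambusi, Belloni and Giuliani \cite{BBG} found small quasi periodic solutions of the two equations which stay close for all times. We ask which solutions of \eqref{NLS} can be approximated in this way.

For $\varphi=\sum\varphi_ne^{\im nx}$ put $\|\varphi\|_{\rho,s}^2:=\sum\jb n^{2s}e^{2\rho|n|}|\varphi_n|^2$, where $\jb n:=1+|n|$. The norm of $H^s$ is $\|\cdot\|_s:=\|\cdot\|_{0,s}$.

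\begin{theorem}\label{main}
Let $a_1=1$ and let $s\ge1$ be an integer. Let $\bP$ be a probability measure on $H^s$ under which the Fourier coefficients are independent and have densities in $\C$. Denote by $\varphi$ the solution of \eqref{NLS} with datum $\varphi(0)$.
\begin{itemize}
\item[(i)] For $\bP$-almost every datum there exist, for all large $c$, analytic quasi periodic solutions $\psi_c$ of \eqref{KGpsi} and real numbers $\mu_c,b_c\to0$ such that
\begin{equation}\label{limit}
\lim_{c\to\infty}\ \sup_{t\in\R}\big\|e^{\im(c^2+\mu_c)t}\psi_c(t,\cdot+b_ct)-\varphi(t)\big\|_s=0 .
\end{equation}
Moreover $\mu_c=b_c=0$ for all $c$ outside a set of finite Lebesgue measure.
\item[(ii)] Given $\e>0$, for every large $c$ there is a set of data of probability at least $1-\e$ for which \eqref{KGpsi} has a quasi periodic solution with $\sup_{t\in\R}\|e^{\im c^2t}\psi_c(t)-\varphi(t)\|_s\le\e$.
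\end{itemize}
\end{theorem}

For instance, $\bP$ can be any Gaussian measure on $H^s$ with independent non degenerate Fourier coefficients. Almost every solution then fills a torus of full dimension.

Theorem \ref{main} is deduced from a quantitative result on finite gap solutions. Each solution of \eqref{NLS} has actions $I_n$ and frequencies $\omega_n(I)$, $n\in\Z$ (see Section \ref{sec:birk}; for $a_1=-1$ this concerns small solutions). Fix a finite set $\cJ\subset\Z$. Put $\Xi:=(0,\infty)^\cJ$ if $a_1=1$, and $\Xi:=(0,r_*)^\cJ$, with a small $r_*=r_*(\cJ)$, if $a_1=-1$. A solution \emph{has actions $\xi\in\Xi$} if $I_j=\xi_j$ for $j\in\cJ$ and $I_n=0$ otherwise. It is quasi periodic with frequency $\omega(\xi):=(\omega_j(\xi))_{j\in\cJ}$. We set $\one:=(1,\dots,1)$.

\begin{theorem}\label{gap}
Let $N:=\#\cJ\ge2$ and $\kappa:=1/(24(N+4))$.
\begin{itemize}
\item[(i)] For every compact $\cK\subset\Xi$ and $\e>0$ there exist $\rho,C,c_0>0$ and, for each $c\ge c_0$, a set $\Xi(c)\subset\cK$ with $|\cK\setminus\Xi(c)|\le\e$, such that the following holds. If $\varphi$ has actions $\xi\in\Xi(c)$, then \eqref{KGpsi} has a quasi periodic solution $\psi_c$, with frequency $\omega(\xi)+c^2\one$, satisfying
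\begin{equation}\label{rate}
\sup_{t\in\R}\big\|e^{\im c^2t}\psi_c(t)-\varphi(t)\big\|_{\rho,0}\le Cc^{-2}.
\end{equation}
\item[(ii)] For almost every $\xi\in\Xi$ there exist $\rho,C,c_0>0$ and a set $\cE\subset\R$ of finite measure such that the following holds. If $\varphi$ has actions $\xi$, then for every $c\ge c_0$ there are a quasi periodic solution $\psi_c$ of \eqref{KGpsi} and $\mu_c,b_c\in\R$ with
\begin{equation}\label{allc}
|\mu_c|+|b_c|+\sup_{t\in\R}\big\|e^{\im(c^2+\mu_c)t}\psi_c(t,\cdot+b_ct)-\varphi(t)\big\|_{\rho,0}\le Cc^{-\kappa}.
\end{equation}
If $c\notin\cE$, then $\mu_c=b_c=0$ and \eqref{rate} holds.
\end{itemize}
\end{theorem}

\subsection{Two obstructions}

The rate in \eqref{rate} cannot be improved, and some solutions have to be excluded in Theorem \ref{main}, at least for $s\ge2$.

\begin{theorem}\label{sharp}
Let $a_1=1$.
\begin{itemize}
\item[(i)] For every finite gap solution $\varphi\neq0$ there is $\e>0$ such that, for large $c$, all solutions $\psi\in C(\R;H^1)$ of \eqref{KGpsi} satisfy $\sup_t\|e^{\im c^2t}\psi(t)-\varphi(t)\|_1\ge\e c^{-2}$.
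\item[(ii)] There are arbitrarily small four gap solutions $\varphi$ with the following property. For some $\e>0$ and all large $c$, every solution $\psi\in C(\R;H^2)$ of \eqref{KGpsi} satisfies
\[
\sup_{t\in\R}\big\|e^{\im(c^2+\mu)t}\psi(t,\cdot+bt)-\varphi(t)\big\|_2\ge\e\qquad\forall\,|\mu|\le1,\ b\in\R .
\]
\end{itemize}
\end{theorem}

We do not know whether one can take $\mu_c=b_c=0$ for \emph{all} large $c$ in \eqref{limit}. For fixed $\omega$ the vector $\omega+c^2\one$ is resonant for a dense set of $c$, so this question is not accessible to the KAM method used here.

\subsection{Discussions}

Convergence on bounded time intervals is classical, see for example \cite{Tsu,MN}, and \cite{FS} for the torus. The first uniform in time result on a compact domain is \cite{BBG}. It concerns tori of dimension $N\ge3$ and small amplitude ${\tt R}$. The NLS solution is selected for each $c$, and the rate $c^{-2}$ is obtained with a loss of four derivatives. Belloni \cite{Bel} treated small two dimensional tori of the complex KG equation, and obtained convergence to a fixed solution along subsequences. Cong, Li and Wu \cite{CLW} treated tori of full dimension, for a small nonlinearity and with a convolution potential as an external parameter, and obtained convergence to a fixed solution along sequences $c_m\ge m^2$.

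In the defocusing case our results need neither smallness nor external parameters, and they apply to a typical solution, fixed in advance, as $c$ tends to infinity continuously. In particular they give uniform approximation of almost periodic solutions of the NLS, a problem raised in \cite{BBG}. The approximating KG solutions are quasi periodic, with more and more frequencies. Unlike \cite{BBG}, we do not compute how $c_0$ depends on the amplitude.

We perturb the finite gap solutions directly, using the Birkhoff coordinates of \cite{GK,KST}. Persistence of large finite gap tori under regular perturbations goes back to Kuksin \cite{Kuk}, and was proved for the NLS by Berti, Kappeler and Montalto \cite{BKM}. Here the perturbation is singular: on the modes $|n|\gtrsim c$ neither the dispersion law nor the nonlinearity is close to that of the NLS. Section \ref{sec:nf} resolves this by using the Floquet frame of the NLS for $|n|\le c^{1/3}$, and averaging for $|n|>c^{1/3}$.

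We then correct the torus and the frame together by a Newton scheme, in the spirit of \cite{LV,CFH}. As in \cite{BBG}, conservation of momentum is essential, and resonances with the sum of two large frequencies need a separate analysis. Differences of large frequencies are treated by an idea of P\"oschel \cite{Pos}. All measure estimates are made on the planes of frequencies swept out by the Gauge and translation symmetries, and this is what gives a result for every $c$. To reach infinitely many gaps we match only finitely many frequencies, as is also done in \cite{CLW}. Theorem \ref{sharp}(ii) is an obstruction of Poincar\'e type. It uses a remnant of a conservation law of the sinh--Gordon equation (cf.\ \cite{DB}) and a resonance studied in \cite{GT}.

\medskip\noindent\textbf{Notations.} We write $x\lesssim y$, or $x=O(y)$, with constants independent of $c$, of the frequency $\omega$, and of all indices. The parameter $c$ is always assumed large. We set
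\[
\tw_n:=\sqrt{1+n^2/c^2},\qquad \lambda_n:=c^2\tw_n=:c^2+\nu_n,
\]
so that $|\nu_n-n^2/2|\le n^4c^{-2}$ and $|\nu_n-\nu_{n'}|\le c\,\big||n|-|n'|\big|$. Further, $\bj:=(j)_{j\in\cJ}$ and $J:=\max_{j\in\cJ}|j|$. For $k\in\Z^\cJ$ we put $|k|:=\sum|k_j|$, $\jb k:=1+|k|$ and $m(k):=\one\cdot k$. Finally $|f|_\cL$ is the sum of the supremum of $|f|$ and the Lipschitz constant of $f$.

\section{Structure of the NLS tori}

\subsection{Birkhoff coordinates}\label{sec:birk}

The Hamiltonian of \eqref{NLS} is $H^\nls=\frac1{2\pi}\int_\T(\frac12|\varphi_x|^2+\frac38a_1|\varphi|^4)\,dx$. Up to a rescaling and a linear change of coordinates, the next statement is Theorem 1.1 of \cite{KM}.

\begin{theorem}[\cite{GK,KST}]\label{birk}
Let $a_1=1$. There is a canonical map $\varphi=\Phi(\zeta)$, with $\Phi(0)=0$ and $d\Phi(0)=\id$, which is a real analytic diffeomorphism of $H^s$ for every integer $s\ge1$. The function $H^\nls\circ\Phi$ is a real analytic function $\mathcal H$ of the actions $I_n=|\zeta_n|^2$ on the cone $\{I\ge0,\ \sum\jb n^2I_n<\infty\}$. The maps $\Phi-\id$ and $\Phi^{-1}-\id$ are real analytic from $H^1$ to $H^2$.
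\end{theorem}

Put $\omega_n:=\partial_{I_n}\mathcal H$ and $(\cT_\theta\zeta)_n:=e^{-\im\theta_n}\zeta_n$. The solutions of \eqref{NLS} are $\Phi(\cT_{t\omega(I)}\zeta)$. The Taylor expansion of $\mathcal H$ is the Birkhoff normal form of the NLS, which is computed to order six in \cite{BFG}. In our normalization, with $\cN:=\sum I_n$,
\begin{equation}\label{taylor}
\mathcal H=\sum_n\frac{n^2}2I_n+\frac{3a_1}8\Big(2\cN^2-\sum_nI_n^2\Big)-\frac9{16}\sum_{j\ne l}\frac{I_j^2I_l}{(j-l)^2}+O(|I|^4).
\end{equation}
In particular, for every finite $\cJ$ the matrix $\sH:=(\partial_{I_l}\omega_j)_{j,l\in\cJ}$ is invertible at the origin, since
\begin{equation}\label{twist}
\sH(0)=\tfrac34a_1(2\,\one\one^t-\id).
\end{equation}

\subsection{Symmetries}

Let $(\cR\varphi)_n:=\overline{\varphi_n}$ and $\tilde\cR:=\Phi^{-1}\cR\Phi$.

\begin{lemma}\label{sym}
One has $\cN=\sum|\varphi_n|^2$, and $\Phi$ commutes with $\cT_\theta$ whenever $\theta_n=\mu+bn$. Moreover $\tilde\cR$ preserves the actions and $\tilde\cR\cT_\theta=\cT_{-\theta}\tilde\cR$ for all $\theta$.
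\end{lemma}

\begin{proof}
The map $\cR$ is antisymplectic and reverses the NLS flow. So each of the functions $\sum|\varphi_n|^2$, $\sum n|\varphi_n|^2$, $I_n\circ\Phi^{-1}\cR$ is conserved and generates a $2\pi$-periodic flow. Let $f$ be one of them, composed with $\Phi$. By \eqref{twist} and analyticity, the finitely supported $\zeta$ whose excited frequencies are rationally independent are dense. Hence $f$ is invariant under all $\cT_\theta$. On the sequences supported in a finite set, the flow of $f$ is therefore a rotation with speeds $\partial_{I_j}f$. By periodicity these are integers, hence constant. Thus $f$ is linear in the actions and equals its quadratic part at $\zeta=0$, which is respectively $\sum I_n$, $\sum nI_n$, $I_n$. The identities for the flows follow.
\end{proof}

\begin{remark}\label{focus}
By Lemma \ref{sym} the map $\Phi$ is odd. Extend it holomorphically near $0$, as a function of $z=(\zeta,\bar\zeta)$. Then $z\mapsto-\im\Phi(\im z)$ is real and canonical, and it transforms the focusing Hamiltonian into $-\mathcal H(-I)$. So, for $a_1=-1$, the statements above hold on a small ball of $H^1$ (cf.\ \cite{KLTZ}). This ball determines $r_*$.
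\end{remark}

\subsection{The phase space}

Fix $\xi_*\in\Xi$ in the set of full measure given by Lemma \ref{nondeg}. Let $\cO$ be a small closed ball centered at $\omega_*:=\omega(\xi_*)$, on which the frequency map has an analytic inverse $\xi(\omega)$. From now on $\omega\in\cO$ is the parameter.

Let $\cI:=\Z\times\{\pm1\}$. For $\alpha=(n,\sigma)$ put $n_\alpha:=n$, $\sigma_\alpha:=\sigma$, $\pi_\alpha:=\sigma n$, and abbreviate $\tw_{n_\alpha}$ by $\tw_\alpha$, and so on. In the variables $z_{(n,1)}:=\tw_n^{-1/2}\psi_n$, $z_{(n,-1)}:=\overline{z_{(n,1)}}$, equation \eqref{KGpsi} is $\im\dot z=\Lambda z+F(z)$, where
\[
\Lambda:=\operatorname{diag}(\sigma_\alpha\lambda_\alpha),\qquad
F(z)_\alpha:=\frac{a_1\sigma_\alpha}{4\tw_\alpha}\sum_{\pi_{\alpha_1}+\pi_{\alpha_2}+\pi_{\alpha_3}=\pi_\alpha}z_{\alpha_1}z_{\alpha_2}z_{\alpha_3}.
\]
The NLS is $\im\dot z=\Lambda^\nls z+F^\nls(z)$. Here $\lambda_n$ is replaced by $n^2/2$ and $\tw_n$ by $1$, and the sum is restricted to $\sigma_{\alpha_1}+\sigma_{\alpha_2}+\sigma_{\alpha_3}=\sigma_\alpha$.

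A second index set $\cI'$ consists of the \emph{normal} indices $(n,\sigma)$, $n\notin\cJ$, and of $2N$ \emph{tangential} indices $\vartheta_j,y_j$, $j\in\cJ$. For tangential indices we set $n_\alpha=\sigma_\alpha=\pi_\alpha=0$. On both index sets $\tw$ denotes $\operatorname{diag}(\tw_\alpha)$. We write $\Lambda_\perp$ and $\Lambda_\perp^\nls$ for the matrices on $\cI'$ defined by the same formulae as $\Lambda$ and $\Lambda^\nls$.

We work with matrices $X(\theta)=\sum_k\wh X(k)e^{-\im k\cdot\theta}$, $\theta\in\T^\cJ$, whose rows and columns are indexed by $\cI$ or $\cI'$. A vector is a matrix with one column $\beta$, for which $n_\beta=\sigma_\beta=\pi_\beta=0$. We call $(\alpha,\beta,k)$ a \emph{triple} if
\begin{equation}\label{mom}
\bj\cdot k=\pi_\alpha-\pi_\beta,
\end{equation}
and we define its \emph{charge} by $q:=\sigma_\alpha-\sigma_\beta-m(k)$. \emph{All matrices and vectors below have coefficients $\wh X_{\alpha\beta}(k)$ which vanish unless \eqref{mom} holds, and which are real Lipschitz functions of $\omega$ on a subset of $\cO$.} We say that $X$ is \emph{Gauge invariant} if its coefficients with $q\ne0$ vanish. The norm
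\[
\|X\|_\rho:=\sum_ke^{\rho|k|}\sup_\alpha\sum_\beta|\wh X_{\alpha\beta}(k)|_\cL
\]
is submultiplicative. Each row of $\wh X(k)$ has at most $2N+2$ non zero entries, and on any triple
\begin{equation}\label{ratio}
\big||n_\alpha|-|n_\beta|\big|\le J|k|,\qquad (\tw_\alpha/\tw_\beta)^{\pm1},\ (\jb{n_\alpha}/\jb{n_\beta})^{\pm1}\le J\jb k .
\end{equation}
Thus $\|\tw X\tw^{-1}\|_{\rho-\varsigma}\lesssim\varsigma^{-1}\|X\|_\rho$ for $0<\varsigma\le1$. The maps $K\mapsto\tw F(K)$ and $K\mapsto\tw F'(K)$ are polynomials, bounded in these norms uniformly in $c$. Identities containing $\Lambda$ are understood coefficientwise.

Let $\sS$ be the involution which exchanges the components $(n,1)$ and $(n,-1)$, and acts as $-1$ on the $\vartheta_j$ and as $+1$ on the $y_j$. We call $X$ \emph{even} if $\sS X(-\theta)\sS=X(\theta)$, and \emph{odd} if $\sS X(-\theta)\sS=-X(\theta)$; for vectors the second $\sS$ is omitted. If $K$ is even, then $F(K)$ and $F'(K)$ are odd. The matrix $\Lambda$ is odd, and the derivation $\cD:=\im(\omega+c^2\one)\cdot\partial_\theta$ reverses parity. We look for an even vector $K$ such that
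\begin{equation}\label{E}
E(K):=(\Lambda-\cD)K+F(K)=0 .
\end{equation}
Since its coefficients are real, $K_{(n,-1)}=\overline{K_{(n,1)}}$, and $K(\theta+(\omega+c^2\one)t)$ is then a solution of the KG equation.

\subsection{The Floquet frame}

For $n\notin\cJ$ put $g_n:=\omega_n-n^2/2$, evaluated at $\xi(\omega)$. Let $\Gamma$ be the matrix on $\cI'$ with entries $\Gamma_{\alpha\alpha}=\sigma_\alpha g_\alpha$ for normal $\alpha$, $\Gamma_{\vartheta_jy_j}=1$, and zero otherwise. Let $\iota$ be the $\cI\times\cI'$ matrix with $\iota_{\alpha\alpha}=1$ for normal $\alpha$ and zero otherwise.

\begin{lemma}\label{frame}
There exist $\rho_*>0$, a vector $K^\nls$ and an $\cI\times\cI'$ matrix $R^\nls$, both even and Gauge invariant, such that $K^\nls$, $R^\nls$ and $(R^\nls)^{-1}$ have finite norm $\|\cdot\|_{4\rho_*}$, and the following holds.
\begin{itemize}
\item[(a)] The solutions of the NLS with actions $\xi(\omega)$ are $K^\nls(\theta+\omega t)$, $\theta\in\T^\cJ$.
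\item[(b)] The column $\vartheta_j$ of $R^\nls$ is $\im\partial_{\theta_j}K^\nls$. With $P^\nls:=(F^\nls)'(K^\nls)$,
\begin{equation}\label{floq}
(\Lambda^\nls+P^\nls-\im\omega\cdot\partial_\theta)R^\nls=R^\nls(\Lambda^\nls_\perp+\Gamma).
\end{equation}
\item[(c)] The matrix $G:=R^\nls-\iota$ satisfies $\|\operatorname{diag}(\jb{n_\alpha})G\|_{4\rho_*}\lesssim1$. Moreover
\begin{equation}\label{asym}
P^\nls_{\alpha\alpha}(\theta)\equiv\tfrac32a_1\sigma_\alpha\cN,\qquad |g_n-\tfrac32a_1\cN|_\cL\lesssim\jb n^{-1}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{sym}, $\tilde\cR\sqrt\xi=\cT_{2\theta_*}\sqrt\xi$ with $\theta_*$ analytic in $\omega$, and $\zeta_*:=\cT_{\theta_*}\sqrt\xi$ is a fixed point of $\tilde\cR$. By the same lemma, for $n\notin\cJ$ and $\theta\in\T^\cJ$ the differential $d\tilde\cR(\cT_\theta\zeta_*)$ acts on the $n$-th coordinate line as $\zeta_n\mapsto e^{2\im\chi_n}\bar\zeta_n$, with $\chi_n(\omega)$ real and independent of $\theta$. Since $\tilde\cR-\cR$ is analytic from $H^1$ to $H^2$, we can take $\chi_n=O(\jb n^{-1})$, uniformly in a complex neighborhood of $\cO$.

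Regard $\Phi$ as a map of sequences indexed by $\cI$, with basis vectors $e_\beta$, and put $K^\nls(\theta):=\Phi(\cT_\theta\zeta_*)$. Define the columns $\vartheta_j$, $y_j$ and the normal columns $\beta$ of $R^\nls$ to be respectively
\[
\im\partial_{\theta_j}K^\nls,\qquad\partial_{\omega_j}K^\nls,\qquad e^{\im\sigma_\beta\chi_\beta}\,d\Phi(\cT_\theta\zeta_*)e_\beta .
\]
Then (a) is clear. For the tangential columns, \eqref{floq} follows by differentiating the equation of $K^\nls$ in $\theta$ and $\omega$. For the normal ones it expresses that the linearized flow in Birkhoff coordinates multiplies $e_\beta$ by $e^{-\im\sigma_\beta\omega_\beta t}$.

The commutation property in Lemma \ref{sym} gives \eqref{mom} and Gauge invariance. The identity $\cR\Phi=\Phi\tilde\cR$ and its differential give evenness. Since $\Phi$ is real, $\overline{K^\nls}=\sS K^\nls$ and $\overline{R^\nls}=\sS R^\nls\sS$ for real $\theta$. Together with evenness, this shows that the Fourier coefficients are real.

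The matrix $R^\nls$ is the product of $d\Phi(\cT_\theta\zeta_*)$, of the phases $e^{\im\sigma_\beta\chi_\beta}$ and of an invertible block of order $2N$. By Theorem \ref{birk} and compactness, $R^\nls$ and its inverse are holomorphic and bounded, as operators on $H^1$, for $|\operatorname{Im}\theta|\le5\rho_*$ and $\omega$ in a complex neighborhood of $\cO$, if $\rho_*$ is small. There the entries of $d\Phi-\id$ are $O(\jb{n_\beta}\jb{n_\alpha}^{-2})$. Cauchy estimates and \eqref{ratio} give all the stated bounds on the norms.

The first part of \eqref{asym} follows from the formula for $F^\nls$ and from $\cN=\sum|\varphi_n|^2$. The coefficient $(\alpha,\alpha,0)$ of \eqref{floq} reads $\sigma_\alpha g_\alpha\wh R^\nls_{\alpha\alpha}(0)=\wh{(P^\nls R^\nls)}_{\alpha\alpha}(0)$. With the bound on $G$, this gives the second part.
\end{proof}

\section{Normal form step}\label{sec:nf}

We call \emph{normal form} a constant matrix $A=\operatorname{diag}(\sigma_\alpha\Omega_{n_\alpha})+\sN$ on $\cI'$, where the only non zero block of $\sN$ is an $N\times N$ matrix $B$ with rows $\vartheta_j$ and columns $y_l$. Such an $A$ is odd. An example is
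\[
A_0:=\Lambda_\perp+\tw^{-1}\Gamma .
\]
Given an even vector $K$, an even invertible matrix $R$ and a normal form $A$, we define the odd matrix $Q=Q(K,R,A)$ by
\begin{equation}\label{Q}
(\Lambda+F'(K)-\cD)R=R(A+Q).
\end{equation}

\begin{theorem}\label{start}
There exist even $K_0$ and $R_0$, defined for $\omega\in\cO$, such that $Q_0:=Q(K_0,R_0,A_0)$ satisfies
\[
\|K_0-K^\nls\|_{2\rho_*}+\|E(K_0)\|_{2\rho_*}\lesssim c^{-2},\qquad
\|R_0-R^\nls\|_{2\rho_*}+\|\tw Q_0\|_{2\rho_*}\lesssim c^{-1/3}.
\]
\end{theorem}

\begin{proof}
The symbol $O(\cdot)$ refers here to a norm $\|\cdot\|_\rho$ with $\rho>2\rho_*$. We decrease $\rho$ slightly, finitely many times, to absorb powers of $\jb k$. For each triple put
\[
\delta:=\sigma_\alpha\lambda_\alpha-\sigma_\beta\lambda_\beta-(\omega+c^2\one)\cdot k=c^2q+\sigma_\alpha\nu_\alpha-\sigma_\beta\nu_\beta-\omega\cdot k,
\]
and denote by $\delta X$ the matrix with coefficients $\delta\wh X_{\alpha\beta}(k)$.

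\emph{The torus.} For vectors $|n_\alpha|\le J|k|$, and $\Lambda-\cD$ is the multiplication by $\delta=c^2q+O(\jb k^2)$. The Gauge invariant part of $E(K^\nls)$ is
\[
\operatorname{diag}\big(\sigma_\alpha(\nu_\alpha-n_\alpha^2/2)\big)K^\nls+(\tw^{-1}-1)F^\nls(K^\nls)=O(c^{-2}).
\]
The coefficients of $E(K^\nls)$ with $q\ne0$ are those of $F(K^\nls)$. Let $K'$ be obtained by dividing them by $-c^2q$. Then $K'=O(c^{-2})$ is even, and $K_0:=K^\nls+K'$ satisfies $E(K_0)=O(c^{-2})$.

\emph{The frame.} Put $M:=c^{1/3}$ and
\[
P:=F'(K^\nls),\qquad T:=PR^\nls-R^\nls\tw^{-1}\Gamma .
\]
Then $\tw P$ and $\tw T$ are $O(1)$. The Gauge invariant part of $P$ is $\tw^{-1}P^\nls$, and $\wh P(k)=0$ for $|m(k)|>2$. Define $R_0:=\iota+G_0$, where
\[
(\wh G_0)_{\alpha\beta}(k):=\begin{cases}
\wh G_{\alpha\beta}(k)&|n_\alpha|\le M,\ q=0,\\
-\wh T_{\alpha\beta}(k)/(c^2q)&|n_\alpha|\le M,\ q\ne0,\\
-\wh P_{\alpha\beta}(k)/\delta&|n_\alpha|>M,\ |k|\le M^{1/2},\ |m(k)|\le2,\ (\alpha,m(k))\ne(\beta,0),\\
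0&\text{otherwise.}\end{cases}
\]
In the third line $\beta$ is normal by \eqref{ratio}, and $|\delta|\gtrsim M$. Indeed, if $\sigma_\alpha=\sigma_\beta$ and $m(k)\ne0$, then $|\delta|\ge c^2-O(cM)$. If $\sigma_\alpha=\sigma_\beta$ and $m(k)=0$, Lemma \ref{sep} applies. If $\sigma_\alpha=-\sigma_\beta$, then $\sigma_\alpha q\ge0$, so that $|\delta|\ge\nu_\alpha-O(M^{1/2})\gtrsim M$.

The matrix $G_0$ is even, because $P,T$ are odd and $q,\delta$ change sign under the symmetry. By Lemma \ref{frame}(c), $R_0-R^\nls=G_0-G=O(M^{-1})$. In particular $R_0$ is invertible and $R_0^{-1}=O(1)$. We have
\begin{equation}\label{resid}
(\Lambda+P-\cD)R_0-R_0A_0=\delta G_0+T+P(R_0-R^\nls)-(R_0-R^\nls)\tw^{-1}\Gamma .
\end{equation}
After multiplication by $\tw$ on the left, the last two terms are $O(M^{-1})$. We show that $\tw(\delta G_0+T)=O(M^{-1})$ as well.

Consider the rows $|n_\alpha|\le M$, where $\tw_\alpha\le2$. If $q=0$, subtract \eqref{floq}, which reads
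\[
\big(\sigma_\alpha n_\alpha^2/2-\sigma_\beta n_\beta^2/2-\omega\cdot k\big)G+P^\nls R^\nls-R^\nls\Gamma=0 .
\]
What remains is $O(M^4c^{-2})$, by the bounds on $\nu_n-n^2/2$ and $\tw_n^{-1}-1$. If $q\ne0$, the coefficient is $-(\delta-c^2q)\wh T/(c^2q)$, which contributes $O(M^2c^{-2})$.

On the rows $|n_\alpha|>M$ write
\[
\tw T=(\tw P\iota-\iota\Gamma)+\tw(PG-G\tw^{-1}\Gamma).
\]
The last term is $O(M^{-1})$ by Lemma \ref{frame}(c) and \eqref{ratio}. In the first one, the coefficients with $|k|>M^{1/2}$ contribute $O(M^{-1})$ by analyticity. Those with $\alpha=\beta$ and $m(k)=0$ are the coefficients of $P^\nls_{\alpha\alpha}-\sigma_\alpha g_\alpha$, and contribute $O(M^{-1})$ by \eqref{asym}. All the others are cancelled exactly by $\tw\,\delta G_0$.

Finally $R_0Q_0$ is the sum of \eqref{resid} and $(F'(K_0)-P)R_0$, and $\tw(F'(K_0)-P)=O(c^{-2})$. Hence $\tw Q_0=O(M^{-1})$.
\end{proof}

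\section{The linearized equation}

We say that a normal form $A$ is \emph{close} if $\|\tw(A-A_0)\|_0\le c^{-1/4}$. Then
\begin{equation}\label{close}
|\Omega_n-\lambda_n-g_n/\tw_n|_\cL\le c^{-1/4}/\tw_n,\qquad B=\id+O(c^{-1/4}).
\end{equation}
In this section and the next one, triples have $\alpha,\beta\in\cI'$. The divisors are
\[
d:=\sigma_\alpha\Omega_\alpha-\sigma_\beta\Omega_\beta-(\omega+c^2\one)\cdot k .
\]
A triple is \emph{trivial} if $k=0$ and either $\alpha=\beta$ or both indices are tangential. We write $[Q]$ for the part of $Q$ carried by the trivial triples. For $\gamma\in(0,1)$, $\tau>0$ and an integer $\ell\ge0$, consider the Melnikov conditions
\begin{equation}\label{mel}
|d|\ge\frac{\gamma}{2^{\ell+1}\jb k^\tau}\cdot\begin{cases}1&\sigma_\alpha\sigma_\beta\ge0,\\ c^{-1/24}&\sigma_\alpha\sigma_\beta=-1,\end{cases}
\qquad\text{for all non trivial triples.}
\end{equation}
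We write $x\prec y$ for $x\le C^{\ell+1}y$, with $C$ independent of $c$ and $\ell$. From here on, constants may depend on $\gamma$ and $\tau$.

\begin{lemma}\label{homo}
Let $A$ be close and satisfy \eqref{mel} on its domain. Let $\rho_*\le\rho'<\rho$ with $\rho-\rho'\gtrsim2^{-\ell}$.
\begin{itemize}
\item[(a)] For every odd vector $f$, the equation $(A-\cD)W=f$ has an even solution with $\|W\|_{\rho'}\prec\|f\|_\rho$.
\item[(b)] For every odd matrix $Q$, the equation $AY-YA-\cD Y+Q=[Q]$ has an even solution with $\|\tw Y\|_{\rho'}\prec c^{1/6}\|\tw Q\|_\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
On Fourier coefficients the operator in (b) is $d+\mathcal A$, with $\mathcal AY:=\sN Y-Y\sN$. Since $\sigma_\alpha=0$ for all tangential indices, $\mathcal A$ commutes with the multiplication by $d$. It preserves the splitting into trivial and non trivial triples, and $\mathcal A^3=0$. On the non trivial triples the inverse is therefore $d^{-1}-d^{-2}\mathcal A+d^{-3}\mathcal A^2$. If $\underline d\le1$ is the right hand side of \eqref{mel}, then $|d^{-r}|_\cL\lesssim\jb k\underline d^{-4}$ for $r\le3$, because the Lipschitz constant of $d$ is $O(\jb k)$. This gives the estimate. The operator reverses parity, so $Y$ is even.

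For (a) the same argument applies with $\mathcal A=\sN$. Only divisors with $\sigma_\beta=0$ occur, so there is no factor $c^{1/6}$. It remains to solve for the tangential components with $k=0$. Since $f$ is odd, $\wh f_y(0)=0$, and we take $\wh W_\vartheta(0):=0$, $\wh W_y(0):=B^{-1}\wh f_\vartheta(0)$.
\end{proof}

\section{Measure estimates}

Let $V:=\operatorname{span}(\one,\bj)$. The letter $\Sigma$ denotes any plane parallel to $V$, and $|\cdot|_\Sigma$ is the area of the intersection with $\Sigma$. Put
\[
\nabla_Vf:=(\one\cdot\partial_\omega f,\ \bj\cdot\partial_\omega f),\qquad\pp(k):=\nabla_V(\omega\cdot k)=(m(k),\bj\cdot k).
\]
A triple is \emph{rigid} if $\sigma_\alpha=\sigma_\beta$ and $\pp(k)=0$. In this case $\alpha=\beta$ or both indices are tangential, so that $q=0$ and $d=-\omega\cdot k$. The divisors of the NLS are $d^\nls:=\sigma_\alpha\omega_\alpha-\sigma_\beta\omega_\beta-\omega\cdot k$.

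\subsection{The single resonant sets}

\begin{lemma}\label{trans}
Let the radius of $\cO$ be small enough. For every close $A$, every non rigid triple and every $\eta>0$,
\[
\big|\{|d|<\eta\}\big|_\Sigma\lesssim\tw_\alpha\eta,\qquad\big|\{|d^\nls|<\eta\}\big|_\Sigma\lesssim\eta .
\]
\end{lemma}

\begin{proof}
By Fubini's theorem it suffices to find a unit vector $e\in V$ along which the difference quotients of $d$ are $\gtrsim1/\tw_\alpha$ in modulus. The $g_n$ are uniformly Lipschitz, so this is clear when $|\pp(k)|$ exceeds a constant $p_*$. Let then $|\pp(k)|\le p_*$, which implies $\tw_\beta/\tw_\alpha=1+O(1/c)$.

Suppose first that $|n_\alpha|>n_*$, a large constant. Then both indices are normal, and \eqref{asym}, \eqref{close} give
\[
d=\mathrm{const}+\tw_\alpha^{-1}\big(\tfrac32a_1(\sigma_\alpha-\sigma_\beta)\cN+r\big)-\omega\cdot k,\qquad|r|_\cL\lesssim n_*^{-1}+c^{-1/4}.
\]
If $\sigma_\alpha=\sigma_\beta$, then $\pp(k)\ne0$ and we take $e$ with $e\cdot k\ne0$. If $\sigma_\alpha\ne\sigma_\beta$ and $\pp(k)=0$, we take $e$ with $\partial_e\cN(\omega_*)\ne0$. If $\sigma_\alpha\ne\sigma_\beta$ and $\pp(k)\neq0$, we take $e$ with $\partial_e\cN(\omega_*)=0$, and then $e\cdot k\ne0$. Both choices are justified by Lemma \ref{nondeg}(c). Since $e\cdot k$ depends only on $\pp(k)$, which ranges in a finite set, the claim follows if $n_*$ is large and $\cO$ is small.

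If $|n_\alpha|\le n_*$, there are finitely many choices of $(\alpha,\beta,\pp(k))$. Up to a constant and to an error $O(c^{-1/4})$ in $|\cdot|_\cL$, one has $d=\sigma_\alpha g_\alpha-\sigma_\beta g_\beta-\omega\cdot k$. We conclude by Lemma \ref{nondeg}(b), shrinking $\cO$ once more. The proof for $d^\nls$ is the same, with $\tw=1$.
\end{proof}

Let $\Pi^\gamma$ be the set of $\omega\in\cO$ such that $|d^\nls|\ge\gamma\jb k^{-N-2}$ for all non trivial triples with $q=0$. Then
\begin{equation}\label{fullmeas}
|\cO\setminus\Pi^\gamma|\to0\qquad\text{as }\gamma\to0 .
\end{equation}
Indeed, the rigid triples give the usual Diophantine conditions on $\omega$. A non rigid triple with $q=0$ has $\alpha\ne\beta$, and by Lemma \ref{sep} it satisfies $|d^\nls|\ge1$ unless $|n_\alpha|\lesssim\jb k$. So $O(\jb k)$ triples matter for each $k$, and Lemma \ref{trans} applies.

\subsection{The Klein--Gordon resonant set}

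Set $L:=c^\kappa$, so that $c^{1/24}=L^{N+4}$, and fix $\tau_1:=N+2/\kappa$, $\tau:=3\tau_1+6/\kappa$.

\begin{theorem}\label{meas}
Fix $\gamma\in(0,1)$. There exist a function $\sm(c)\lesssim c^{-3\kappa}$, integrable at infinity, and sets $\Pi_0\subset\Pi^\gamma$, depending on $c$, with $|\Pi^\gamma\setminus\Pi_0|_\Sigma\le\sm(c)$, such that the following holds. If $A$ is a close normal form defined on a subset of $\Pi_0$, then the set where \eqref{mel} fails meets each $\Sigma$ in a set of area at most $2^{-\ell-1}\sm(c)$.
\end{theorem}

\begin{proof}
Let $\Pi_0$ be the set of $\omega\in\Pi^\gamma$ such that
\begin{equation}\label{cone}
|(\omega+c^2\one)\cdot k\pm c\,\bj\cdot k|\ge\jb k^{-\tau_1}\qquad\text{whenever }|k|>L,\ \pp(k)\ne0 .
\end{equation}
Then $|\Pi^\gamma\setminus\Pi_0|_\Sigma\lesssim\sum_{|k|>L}\jb k^{-\tau_1}\lesssim c^{-2}$. The non trivial rigid triples satisfy \eqref{mel} on all of $\Pi^\gamma$. We divide the non rigid ones into three classes.

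\smallskip\emph{Case $|k|>L$.} Here $c\le\jb k^{1/\kappa}$. Put $n(k):=C_1\jb k^{\tau_1+3/\kappa}$, with $C_1$ large. If $|n_\alpha|>n(k)$, both indices are normal, $|n_\beta|\ge|n_\alpha|/2$, and we use $\Omega_n=c|n|+O(c^3/|n|)$. For $\sigma_\alpha=-\sigma_\beta$ this gives $|d|\ge c|n_\alpha|-O(c^2|k|)\ge1$. For $\sigma_\alpha=\sigma_\beta$ we have $\pp(k)\ne0$, and $n_\alpha,n_\beta$ have the same sign. So $d$ differs from $\pm c\,\bj\cdot k-(\omega+c^2\one)\cdot k$ by $O(c^3/n(k))$, and \eqref{cone} gives $|d|\ge\frac12\jb k^{-\tau_1}$.

There remain $O(n(k))$ triples for each $k$, all with $\tw_\alpha\lesssim n(k)$. By Lemma \ref{trans} they exclude an area
\[
\lesssim2^{-\ell}\sum_{|k|>L}n(k)^2\jb k^{-\tau}\lesssim2^{-\ell}c^{-2}.
\]

\emph{Case $|k|\le L$, $q=0$.} Here $\alpha\ne\beta$. If $|n_\alpha|\ge C_2L$, with $C_2$ large, Lemma \ref{sep} gives $|d|\ge1$. Otherwise \eqref{close} gives $|d-d^\nls|\lesssim c^{-1/4}$, which is much smaller than $\gamma L^{-N-2}$. Hence $|d|\ge\frac12\gamma\jb k^{-N-2}$. Nothing is excluded.

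\smallskip\emph{Case $|k|\le L$, $q\ne0$.} If $\sigma_\alpha\sigma_\beta\ge0$, then $|d|\ge c^2-O(cL)\ge1$. Let $\sigma_\alpha=-\sigma_\beta\neq0$ and put $m:=\sigma_\alpha m(k)\ne2$. Then
\[
\sigma_\alpha d=c^2(\tw_\alpha+\tw_\beta-m)+O(L).
\]
So $|d|\ge1$ unless, for a suitable constant $C_3$,
\begin{equation}\label{active}
m\ge3,\qquad|\tw_\alpha+\tw_\beta-m|\le C_3Lc^{-2}.
\end{equation}
Let $\mathcal M(c)$ be the number of triples in this class which satisfy \eqref{active}. For each of them $\tw_\alpha,\tw_\beta=m/2+O(L/c)$, and so $c\le|n_\alpha|,|n_\beta|\lesssim Lc$ and $\tw_\alpha\lesssim L$. By Lemma \ref{trans} they exclude an area $\lesssim2^{-\ell}L^{-N-3}\mathcal M(c)$. We can thus take
\[
\sm(c):=C\big(c^{-2}+L^{-N-3}\mathcal M(c)\big).
\]

It remains to estimate $\mathcal M$. For fixed $k$ and $\sigma_\alpha$ the sum $n_\alpha+n_\beta$ is fixed by \eqref{mom}, and $n_\alpha,n_\beta$ have opposite signs. Increasing $|n_\alpha|$ by one increases $\tw_\alpha+\tw_\beta$ by $\gtrsim1/c$. Hence \eqref{active} holds for $O(1)$ values of $n_\alpha$. This gives $\mathcal M(c)\lesssim L^N$ and $\sm(c)\lesssim c^{-3\kappa}$.

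Now fix the triple and let $c$ vary in $[X,2X]$. Since $\partial_c\tw_n=-(\tw_n^2-1)/(c\tw_n)$, the function $\tw_\alpha+\tw_\beta$ is decreasing, with slope $\gtrsim1/X$ in modulus as long as it exceeds $5/2$. So \eqref{active} holds on a set of $c$ of measure $O(X^{\kappa-1})$. The number of triples to be considered is $O(X^{\kappa N}X^{1+\kappa})$. Therefore $\int_X^{2X}\mathcal M\,dc\lesssim X^{\kappa(N+2)}$ and $\int_X^{2X}\sm\,dc\lesssim X^{-\kappa}$, which is summable over dyadic $X$.
\end{proof}

\section{KAM theorem}

Put $\rho_\ell:=\rho_*(1+2^{-\ell})$. Given even $K_\ell,R_\ell$ and a normal form $A_\ell$, defined on $\Pi_\ell\subset\Pi_0$, we set
\[
e_\ell:=\|E(K_\ell)\|_{\rho_\ell},\qquad\e_\ell:=e_\ell+\|\tw Q(K_\ell,R_\ell,A_\ell)\|_{\rho_\ell}.
\]
Let $\Pi_{\ell+1}$ be the subset of $\Pi_\ell$ where $A_\ell$ satisfies \eqref{mel}.

\begin{lemma}\label{step}
There is $C\ge2$, independent of $c$ and $\ell$, with the following property. Assume that $A_\ell$ is close and that
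\begin{equation}\label{ind}
\|K_\ell-K_0\|_{\rho_\ell}+\|R_\ell-R_0\|_{\rho_\ell}\le c^{-1/8},\qquad\hat\e_\ell:=C^{\ell+2}c^{1/6}\e_\ell\le c^{-1/8}.
\end{equation}
Then there exist even $K_{\ell+1},R_{\ell+1}$ and a normal form $A_{\ell+1}$, defined on $\Pi_{\ell+1}$, such that in the norm $\|\cdot\|_{\rho_{\ell+1}}$
\begin{gather*}
\|K_{\ell+1}-K_\ell\|\le C^{\ell+1}e_\ell,\qquad
c^{-1/6}\|R_{\ell+1}-R_\ell\|+\|\tw(A_{\ell+1}-A_\ell)\|\le C^{\ell+1}\e_\ell,\\
e_{\ell+1}\le C^{\ell+1}e_\ell\e_\ell,\qquad\e_{\ell+1}\le C^{\ell+1}c^{1/6}\e_\ell^2 .
\end{gather*}
\end{lemma}

\begin{proof}
We drop the index $\ell$ and write $+$ for $\ell+1$. The interval $[\rho_{\ell+1},\rho_\ell]$ is divided into a fixed number of equal parts, and each estimate below uses up at most one of them. By \eqref{ind} and Theorem \ref{start}, the norms of $K$ and $R^{\pm1}$ are $O(1)$.

\emph{Correction of the torus.} By Lemma \ref{homo}(a) we solve $(A-\cD)W=-R^{-1}E(K)$, with $\|W\|\prec e$, and put $K_+:=K+RW$. By \eqref{Q} and the Leibniz rule,
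\[
E(K_+)=RQW+\big(F(K+RW)-F(K)-F'(K)RW\big).
\]
Thus $\|E(K_+)\|\prec e\e$.

\emph{Correction of the frame.} The matrix $Q':=Q(K_+,R,A)$ equals $Q+R^{-1}(F'(K_+)-F'(K))R$, so that $\|\tw Q'\|\prec\e$. Let $Y$ be given by Lemma \ref{homo}(b) applied to $Q'$. Then $\|\tw Y\|\prec c^{1/6}\e$, and $R_+:=R(\id+Y)$ is even and invertible. It satisfies
\begin{equation}\label{conj}
\begin{gathered}
(\Lambda+F'(K_+)-\cD)R_+=R_+(A+[Q']+Q''),\\
Q'':=(\id+Y)^{-1}(Q'Y-Y[Q']),
\end{gathered}
\end{equation}
with $\|\tw Q''\|\prec c^{1/6}\e^2$. Since $[Q']$ is odd, it is the sum of a normal form and of one block $B'$ with rows $y_j$ and columns $\vartheta_l$. We set $A_+:=A+[Q']-B'$, so that $Q(K_+,R_+,A_+)=B'+Q''$.

\emph{The block $B'$ is quadratically small.} Differentiating \eqref{E} in $\theta$ gives
\[
(\Lambda+F'(K_+)-\cD)\,\im\partial_\theta K_+=\im\partial_\theta E(K_+).
\]
By \eqref{conj}, the matrix $Z:=R_+^{-1}\im\partial_\theta K_+$, which has $N$ columns, solves
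\[
(A_++B'+Q''-\cD)Z=R_+^{-1}\im\partial_\theta E(K_+).
\]
Take the rows $y_j$ of the coefficient $k=0$. The terms with $A_+$ and $\cD$ do not contribute, and hence $|B'\wh Z_\vartheta(0)|_\cL\prec\|E(K_+)\|+\|Q''\|$. By Lemma \ref{frame}(b), Theorem \ref{start} and \eqref{ind}, we have $\wh Z_\vartheta(0)=\id+O(c^{-1/8})$. So $\|\tw B'\|\prec c^{1/6}\e^2$.
\end{proof}

\begin{theorem}\label{KAM}
Fix $\gamma\in(0,1)$. For all large $c$ there is a set $\Pi(c)\subset\Pi^\gamma$, with
\begin{equation}\label{final}
|\Pi^\gamma\setminus\Pi(c)|_\Sigma\le2\sm(c)\qquad\text{for every }\Sigma,
\end{equation}
on which \eqref{E} has an even solution with $\|K-K^\nls\|_{\rho_*}\lesssim c^{-2}$. The set $\{(c,\omega):\omega\in\Pi(c)\}$ is Borel.
\end{theorem}

\begin{proof}
By Theorem \ref{start}, $e_0\lesssim c^{-2}$ and $\hat\e_0\lesssim c^{-1/6}$. As long as Lemma \ref{step} applies, $\hat\e_{\ell+1}\le\hat\e_\ell^2$ and $e_{\ell+1}\le\hat\e_\ell e_\ell$. Summing the increments we get
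\[
\|K_\ell-K_0\|_{\rho_\ell}\lesssim c^{-2},\qquad\|R_\ell-R_0\|_{\rho_\ell}\lesssim c^{-1/6},\qquad\|\tw(A_\ell-A_0)\|_0\lesssim c^{-1/3},
\]
uniformly in $\ell$. So the assumptions of Lemma \ref{step} hold at every step. On $\Pi(c):=\bigcap\Pi_\ell$ the vectors $K_\ell$ converge in $\|\cdot\|_{\rho_*}$ to a solution of \eqref{E}. Theorem \ref{meas}, summed over $\ell$, gives \eqref{final}. Every step is defined by convergent series of Borel functions of $(c,\omega)$ and by countably many inequalities, whence the last assertion.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{gap}}

Let $\omega\in\Pi(c)$, and let $\varphi$ correspond to $K^\nls(\theta+\omega t)$. Define $\psi_c$ by
\[
(\psi_c)_n(t):=\tw_n^{1/2}K_{(n,1)}(\theta+(\omega+c^2\one)t).
\]
It solves \eqref{KGpsi}. Gauge invariance gives $K^\nls_{(n,1)}(\theta+(\omega+c^2\one)t)=e^{-\im c^2t}\varphi_n(t)$. Since $|n|\le J|k|$ and $\tw_n^{1/2}-1=O(n^2c^{-2})$, Theorem \ref{KAM} gives \eqref{rate} with $\rho=\rho_*/(2J)$.

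Countably many sets $\xi(\cO)$ cover almost all of $\Xi$, and finitely many cover $\cK$ up to a set of measure $\e/2$. By \eqref{final} and Fubini's theorem, $|\Pi^\gamma\setminus\Pi(c)|\lesssim\sm(c)$. Together with \eqref{fullmeas}, this proves (i).

For (ii), by \eqref{fullmeas} it suffices to consider almost every $\omega$ in a fixed $\Pi^\gamma$. As $\sm$ is integrable, the set $\cE:=\{c\ge c_0:\omega\notin\Pi(c)\}$ has finite measure for almost every $\omega$. For $c\notin\cE$ we are done.

By the theorems of Fubini and Lebesgue, almost every $\omega\in\Pi^\gamma$ is also a density point of $\Pi^\gamma$ within the plane $\omega+V$. In the disc of this plane with center $\omega$ and radius $c^{-\kappa}$, the set $\Pi^\gamma$ then has area at least $c^{-2\kappa}>2\sm(c)$, for all large $c$. By \eqref{final} the disc contains a point
\[
\omega'=\omega+\mu_c\one+b_c\bj\in\Pi(c),\qquad|\mu_c|+|b_c|\lesssim c^{-\kappa}.
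\]
Let $\psi_c$ be the solution constructed above for $\omega'$ and the same $\theta$. Making the parameter explicit, Gauge invariance and \eqref{mom} give
\[
K^\nls_{(n,1)}\big(\omega';\theta+(\omega'+c^2\one)t\big)=e^{-\im(c^2+\mu_c+b_cn)t}K^\nls_{(n,1)}(\omega';\theta+\omega t).
\]
Since $K^\nls$ is Lipschitz in the parameter, \eqref{allc} follows.\qed

\subsection{Proof of Theorem \ref{main}}

For finite sets $\cJ_0\subset\cJ$ define
\[
\Theta(I):=\big((\omega_j(I))_{j\in\cJ_0},\,(I_j)_{j\in\cJ\setminus\cJ_0}\big)\in\R^\cJ .
\]
We denote by $I(\varphi)$ the actions of the datum.

\begin{lemma}\label{ac}
A real analytic function $f\not\equiv0$ on $H^s$ is $\bP$-almost surely non zero. The law of $\Theta(I(\varphi))$ is absolutely continuous.
\end{lemma}

\begin{proof}
Choose a trigonometric polynomial and $r>0$ such that $f\ne0$ in the ball of radius $r$ around it. Condition on the part of the datum with $|n|>n_0$, where $n_0$ exceeds the degree of the polynomial. If this part has norm less than $r$, then $f$ is a non zero analytic function of finitely many variables having a joint density. So $\bP(f=0)$ is at most the probability that this part has norm at least $r$, which tends to $0$ as $n_0\to\infty$.

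The Jacobian of $\Theta\circ I$ with respect to $(\operatorname{Re}\varphi_j)_{j\in\cJ}$ is analytic. By \eqref{taylor} and \eqref{twist} it does not vanish at small positive multiples of $\sum_{j\in\cJ}e^{\im jx}$. Hence it is almost surely non zero. We conclude by conditioning on the other real coordinates and using the inverse function theorem.
\end{proof}

\begin{lemma}\label{approx}
For almost every datum and every $\e>0$ there exist $\cJ_0\subset\cJ$, with $\#\cJ\ge2$, and a solution $\varphi'$ with actions $\xi\in(0,\infty)^\cJ$, such that
\[
\Theta(\xi)=\Theta(I(\varphi)),\qquad\sup_{t\in\R}\|\varphi(t)-\varphi'(t)\|_s\le\e .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{ac} and \eqref{twist}, almost surely all the actions $I_n$ are positive and all the matrices $(\partial_{I_l}\omega_j(I))_{j,l\in\cJ_0}$ are invertible. Let $\zeta(t):=\Phi^{-1}(\varphi(t))$. This curve lies in the compact set $\{\cT_\theta\zeta(0)\}\subset H^s$. So there is $\eta>0$ such that $\|\zeta'-\zeta(t)\|_s\le3\eta$ implies $\|\Phi(\zeta')-\varphi(t)\|_s\le\e$, for all $t$.

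Choose $\cJ_0$ so large that $\sum_{n\notin\cJ_0}\jb n^{2s}I_n\le\eta^2$. For $\cJ\supset\cJ_0$ put $\xi_j:=I_j$ if $j\in\cJ\setminus\cJ_0$. By the implicit function theorem, if $\cJ$ is large the equations $\omega_j(\xi)=\omega_j(I)$, $j\in\cJ_0$, have a positive solution $(\xi_j)_{j\in\cJ_0}$ with $\sum_{j\in\cJ_0}\jb j^{2s}(\sqrt{\xi_j}-\sqrt{I_j})^2\le\eta^2$. Let $\zeta'(t)$ be the solution with actions $\xi$ and with the same initial angles as $\zeta$. The angles of index $j\in\cJ_0$ agree for all times, and therefore $\|\zeta'(t)-\zeta(t)\|_s\le3\eta$.
\end{proof}

We prove (i). Let $\mathcal Z_\cJ\subset(0,\infty)^\cJ$ be the null set excluded in Theorem \ref{gap}(ii). Each of the countably many sets $\Theta(\mathcal Z_\cJ)$ is null. By Lemma \ref{ac}, almost surely $\Theta(I(\varphi))\notin\Theta(\mathcal Z_\cJ)$ for all $\cJ_0\subset\cJ$. So Theorem \ref{gap}(ii) applies to the solutions given by Lemma \ref{approx}.

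For $r=1,2,\dots$ let $\varphi^{(r)}$ be such a solution with $\e=1/r$, and let $\cE_r$ be its exceptional set. Choose an increasing sequence $c_r\to\infty$ such that $|\cE_r\cap[c_r,\infty)|\le2^{-r}$, and such that for $c\ge c_r$ the left hand side of \eqref{allc}, for $\varphi^{(r)}$ and with the $H^s$ norm, is at most $1/r$. For $c\in[c_r,c_{r+1})$ take the $\psi_c,\mu_c,b_c$ associated with $\varphi^{(r)}$. Then \eqref{limit} holds, and $\mu_c=b_c=0$ outside $\bigcup_r\cE_r\cap[c_r,\infty)$, which has finite measure.

We prove (ii). Given $\cJ_0\subset\cJ$ and a cube $\cK=[1/r,r]^\cJ$, consider the closed set of data for which Lemma \ref{approx} holds with $\e/2$, with these index sets and with $\xi\in\cK$. Finitely many such sets cover probability $1-\e/2$. From each of them remove the data with $\Theta(I(\varphi))\in\Theta(\cK\setminus\Xi(c))$. By Theorem \ref{gap}(i), the measure of $\Theta(\cK\setminus\Xi(c))$ can be made as small as we wish, for all large $c$. By Lemma \ref{ac} we can thus arrange that the total probability removed is at most $\e/2$. For the remaining data, \eqref{rate} applied to $\varphi'$ gives the claim.\qed

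\subsection{Proof of Theorem \ref{sharp}}

(i) Put $\tilde\psi:=e^{\im c^2t}\psi$ and $\eta:=\sup_t\|\tilde\psi-\varphi\|_1$. We may assume $\eta\le c^{-2}$. Fix $n$ with $(\varphi(0)^3)_n\ne0$. For $0\le t\le\pi c^{-2}$ we have $\tw^{-1/2}\tilde\psi(t)=\varphi(0)+O(c^{-2})$ in $H^1$, and \eqref{KGpsi} gives
\[
\im\partial_t\tilde\psi_n=\nu_n\varphi_n(0)+\tfrac14e^{\im c^2t}\big[(e^{-\im c^2t}\varphi(0)+e^{\im c^2t}\bar\varphi(0))^3\big]_n+O(c^{-2}).
\]
Multiply by $e^{2\im c^2t}$ and integrate over this interval. The right hand side gives $\frac\pi4c^{-2}(\varphi(0)^3)_n+O(c^{-4})$. On the left, $\partial_t\varphi_n$ contributes $O(c^{-4})$, and $\partial_t(\tilde\psi_n-\varphi_n)$ contributes $O(\eta)$ after an integration by parts. Hence $\eta\gtrsim c^{-2}$.

\smallskip(ii) \emph{An exact identity.} Let $u$ solve \eqref{KG}. Put $p:=u_t/c$, $f(u):=c^2u+u^3$ and $\partial:=c^{-1}\partial_t$, so that $\partial u=p$ and $\partial p=u_{xx}-f(u)$. Integrating by parts on $\T$ one finds
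\begin{gather*}
\partial\int p_xu_{xx}=3\int uu_x^3,\qquad
\partial\int(p^3u_x+pu_x^3)=-\int f(u)(3p^2u_x+u_x^3),\\
\partial\int\big(3c^2u^2+\tfrac32u^4\big)pu_x=3\int f(u)(p^2u_x-u_x^3).
\end{gather*}
Adding the last two identities to $\frac43c^2$ times the first one, we obtain a polynomial functional $\mathcal Q$, continuous on $H^2\times H^1$, with
\[
\partial\mathcal Q(u,p)=-4\int u^3u_x^3\,dx .
\]
By density this holds for solutions in $H^2\times H^1$. Consequently, \emph{if $\psi$ is bounded in $H^2$, the time average of $\int u^3u_x^3\,dx$ vanishes}.

\emph{A necessary condition.} Put $\cW(\varphi):=\frac18\int(\varphi+\bar\varphi)^3(\varphi_x+\bar\varphi_x)^3dx$, and expand $\cW(e^{-\im\phi}\varphi)=\sum_{|l|\le6}e^{-\im l\phi}\cW_l(\varphi)$. Let $\varphi$ be a finite gap solution, and suppose that the supremum in (ii) is $\eta\le1$. Since $u=\tw^{-1/2}(\psi+\bar\psi)/\sqrt2$ and $\cW$ is translation invariant,
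\[
\int u^3u_x^3\,dx=\sum_{|l|\le6}e^{-\im l(c^2+\mu)t}\cW_l(\varphi(t))+O(\eta+c^{-2}).
\]
The terms with $l\ne0$ have time average $O(c^{-2})$, by an integration by parts. So the time average of $\cW_0(\varphi(t))$ is $O(\eta+c^{-2})$. It suffices to find small solutions for which this average is not zero.

\emph{A resonant torus.} Take $\cJ=\{-2,-1,1,2\}$ and $k=(1,-2,2,-1)$, so that $\sum k_jj^l=0$ for $l=0,1,2$. By \eqref{taylor}, $k\cdot\omega(\xi)=-\frac34k\cdot\xi+O(|\xi|^2)$. For every small $r$ there is therefore $\xi\in[r,2r]^4$ with $k\cdot\omega(\xi)=0$.

In $\cW_0$, the coefficient of a monomial $z_{\alpha_1}\cdots z_{\alpha_6}$ with $\sum\sigma_{\alpha_i}=\sum\pi_{\alpha_i}=0$ is a non zero multiple of the third elementary symmetric function of the $\pi_{\alpha_i}$, which equals $\frac13\sum\pi_{\alpha_i}^3$. For $\varphi_{-2}\bar\varphi_{-1}^2\varphi_1^2\bar\varphi_2$ this last sum is $-12$. Hence the $k$-th Fourier coefficient of $\theta\mapsto\cW_0(\Phi(\cT_\theta\sqrt\xi))$ is
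\[
C\sqrt{\xi_{-2}\xi_2}\,\xi_{-1}\xi_1+O(r^{7/2}),\qquad C\ne0,
\]
and does not vanish for small $r$. Averaging along $\theta+\omega(\xi)t$ does not change this coefficient, because $k\cdot\omega(\xi)=0$. So the time average is non zero for some initial angle $\theta$.\qed

\appendix
\section{Frequencies and small divisors}

\begin{lemma}\label{sep}
Let $1\le X\le c$, and let $\alpha\ne\beta$ be indices in $\cI$ with $|n_\alpha|\ge X$ and $|\pi_\alpha-\pi_\beta|\le X/2$. Then $|\sigma_\alpha\nu_\alpha-\sigma_\beta\nu_\beta|\ge X/4$. The same holds, for any $X\geq1$, with $\nu_n$ replaced by $n^2/2$.
\end{lemma}

\begin{proof}
If $\sigma_\alpha=-\sigma_\beta$, use $\nu_n\ge|n|/3$. Otherwise $n_\alpha\ne n_\beta$ have the same sign and modulus at least $X/2$. For $x\ge X/2$ the derivative of $\nu_x$ is $x(1+x^2/c^2)^{-1/2}\ge X/4$.
\end{proof}

\begin{lemma}\label{nondeg}
Let $N\ge2$. At almost every $\xi_*\in\Xi$ the following holds.
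\begin{itemize}
\item[(a)] The matrix $\sH$ is invertible.
\item[(b)] $\nabla_V(\sigma_\alpha g_\alpha-\sigma_\beta g_\beta)\ne\pp(k)$ for every non rigid triple.
\item[(c)] $\nabla_V\cN$ is not a real multiple of an integer vector.
\end{itemize}
\end{lemma}

\begin{proof}
After multiplication by $\det\sH$, these are countably many conditions of non vanishing of analytic functions of $\xi$. It suffices to check that none of the functions vanishes identically near $\xi=0$. For (a) this is \eqref{twist}.

We have $\partial_\omega\cN=\sH^{-1}\one$, which at $\xi=0$ equals $\frac{4a_1}{3(2N-1)}\one$. By \eqref{taylor}, $g_n=\frac32a_1\cN+O(|\xi|^2)$. So at $\xi=0$ the vector in (b) is zero if $\sigma_\alpha=\sigma_\beta$, in which case $\pp(k)\ne0$. If $\sigma_\alpha\ne\sigma_\beta$, its first component is $(\sigma_\alpha-\sigma_\beta)\frac{2N}{2N-1}$, which is not an integer for $N\ge2$.

For (c) we show that the ratio of the two components of $\nabla_V\cN$ is not constant. At $\xi=0$ it is the mean $\bar\jmath$ of the elements of $\cJ$. Put $x:=\bj-\bar\jmath\one$. We need $x\cdot\sH^{-1}\one\not\equiv0$. Both $x$ and $\one$ are eigenvectors of $\sH(0)$, and they are orthogonal. So the part of $x\cdot\sH^{-1}\one$ which is linear in $\xi$ is a non zero multiple of the second derivative of $\sum_{j\ne l}\xi_j^2\xi_l(j-l)^{-2}$ in the directions $x$ and $\one$. In this derivative the coefficient of $\xi_j$ is $2\sum_{l\ne j}(x_j+2x_l)(j-l)^{-2}$. Take $j=\max\cJ$ and put $h_l:=j-l>0$ for $l\ne j$. Then $x_j=\frac1N\sum h_l$, and half the coefficient is
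\[
\frac3N\sum_lh_l\sum_lh_l^{-2}-2\sum_lh_l^{-1}.
\]
For $N=2$ this is negative. For $N\ge3$ it is positive, because Chebyshev's sum inequality gives $\sum h_l\sum h_l^{-2}>(N-1)\sum h_l^{-1}$.
\end{proof}

\end{document}
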